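# Crystallization on the sphere: the sharp remainder for logarithmic and Riesz energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal logarithmic energy of $N$ points on $\mathbb S^2$ is
$$\left(\tfrac12-\log2\right)N^2-\tfrac12N\log N+C_{\log}N+\Theta(\sqrt N).$$
This disproves the conjecture that the remainder is $O(\log N)$. We also find the exact order of the remainder for every Riesz exponent $s>-2$, including the Thomson problem. One configuration, computable in polynomial time, attains this order for all $s$. Logarithmic and Thomson minimizers have $\Theta(\sqrt N)$ topological defects.

## 1. Introduction

For an $N$-point set $\omega\subset\mathbb S^2$ put
$$E_s(\omega)=\sum_{x\ne y}|x-y|^{-s}\quad(s\neq0),\qquad E_0(\omega)=-\sum_{x\ne y}\log|x-y| .$$
Let $\mathcal E_s(N)$ be the infimum of $E_s$ if $s\ge0$, and the supremum if $s<0$.

Let $\Lambda\subset\mathbb C$ be the triangular lattice of covolume one, with minimal distance $a=(2/\sqrt3)^{1/2}$. Let $\zeta_\Lambda(s)$ be the continuation of $\sum_{\lambda\ne0}|\lambda|^{-s}$, and put
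$$A_s(N)=\frac{2^{1-s}}{2-s}N^2+\frac{\zeta_\Lambda(s)}{(4\pi)^{s/2}}N^{1+s/2}\qquad(s\ne0,2).$$
Define $A_2$ as the limit of this expression at $s=2$, and $A_0$ as its derivative at $s=0$:
$$A_2(N)=\tfrac14N^2\log N-0.08576\ldots N^2,\qquad A_0(N)=\left(\tfrac12-\log2\right)N^2-\tfrac12N\log N+C_{\log}N,$$
where $C_{\log}=2\log2+\frac12\log\frac23+3\log\frac{\sqrt\pi}{\Gamma(1/3)}=-0.0556\ldots$

### Previous results

Brauchart, Hardin and Saff [4] conjectured that $\mathcal E_s(N)=A_s(N)+o(N^{1+s/2})$. Random configurations, such as the zeros of elliptic polynomials [1, 7], give terms of the right orders with non-optimal constants.

Bétermin and Sandier [3] proved that the linear term of $\mathcal E_0$ exists, and reduced its value to a planar problem. In 2026 OpenAI [18] proved the Cohn–Kumar conjecture [5] that $\Lambda$ is universally optimal. With [3] and [19], this gives $\mathcal E_0(N)=A_0(N)+o(N)$. A direct proof, with rigidity estimates on flat tori, is announced in [26].

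The remainder was expected to be very small. The conjectures in [20, 4] predict
$$\mathcal E_0(N)-A_0(N)=\text{const}\cdot\log N+O(1),\qquad \mathcal E_2(N)-A_2(N)=O(1).\tag{1}$$

Smale's seventh problem [23] asks for a polynomial-time algorithm producing $\omega$ with $E_0(\omega)-\mathcal E_0(N)=O(\log N)$. The best construction we know, by Kabra et al. [14], has energy $A_0(N)+\Theta(N^{2/3})$ under an unproved locality assumption. The earlier constructions surveyed there miss by order $N$ or more. For $s=2$, Steinerberger [24] constructed sets of energy $A_2(N)+o(N^2)$.

Experiments and elasticity theory indicate that large spherical crystals contain "scars" made of about $\sqrt N$ defects [2]. We know of no previous proof of this for minimizers.

### New results

**Theorem 1.** For every $s>-2$ there are $c_s,C_s>0$ such that, for all large $N$,
$$c_sN^{(1+s)/2}\le\pm\bigl(\mathcal E_s(N)-A_s(N)\bigr)\le C_sN^{(1+s)/2}.$$
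The sign is $+$ for $s\ge0$ and $-$ for $s<0$.

Both statements in (1) are therefore false. For the Thomson problem, $s=1$, the remainder has exact order $N$.

**Theorem 2.** A deterministic algorithm, running in time polynomial in $N$, produces an $N$-point set $\omega_N$ such that $|E_s(\omega_N)-\mathcal E_s(N)|\le C_sN^{(1+s)/2}$ for every $s>-2$.

This reduces the gap in Smale's problem to $O(\sqrt N)$. It does not solve that problem.

**Theorem 3.** Let $s>-2$, let $N$ be large, and let $\omega$ attain $\mathcal E_s(N)$.

1. Let $0<\varepsilon<1$. For all but $C_s\varepsilon^{-2}\sqrt N$ points $x\in\omega$, the six nearest neighbours of $x$ lie within $\varepsilon/\sqrt N$ of the vertices of a regular hexagon with centre $x$ and side $a\sqrt{4\pi/N}$.
2. In any Delaunay triangulation of $\omega$, at most $C_s\sqrt N$ vertices have degree other than six. If $s=0$, $s=1$ or $s>2$, there are at least $c_s\sqrt N$ such vertices.

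We use the following computer-assisted planar theorem [18, Lemma 6.2 and (6.5)], as restated in [8, Proposition 4.1]. It enters only in Lemma 4. Write $G_\alpha(z)=e^{-\pi\alpha|z|^2}$ and $\hat f(\xi)=\int f(z)e^{-2\pi iz\cdot\xi}dz$.

**Planar theorem (OpenAI).** For each $\alpha>0$ there is a real radial Schwartz function $f$ on $\mathbb R^2$ with $f\le G_\alpha$, $\hat f\ge0$ and $\hat f(0)-f(0)=\sum_{\lambda\in\Lambda\setminus0}G_\alpha(\lambda)$.

The proof has three parts. The excess energy controls a geometric defect (§§3–4). This defect is at least of order $\sqrt N$, because the sphere has no holomorphic sextic differential (§5). A hierarchy of low-angle grain boundaries attains this order (§§6–7).

## 2. Reduction and notation

Rescale to the sphere $S\subset\mathbb R^3$ of area $N$, with centre $0$, radius $R=\sqrt{N/4\pi}$ and area measure $\sigma$. Throughout, $N$ is large and $X\subset S$ has $N$ points. Constants $c,C>0$ do not depend on $N$ or $X$, and may depend on $s$ when $s$ appears. Distances and balls are those of $\mathbb R^3$. For radial $k$ and $x\in S$, Archimedes' theorem gives
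$$\int_Sk(x-y)\,dy=\int_{u\in\mathbb R^2,\ |u|\le2R}k(u)\,du.\tag{2}$$

Put $\nu=\sum_{x\in X}\delta_x-\sigma$ and $\vartheta(\alpha)=\sum_{\lambda\in\Lambda}G_\alpha(\lambda)-1/\alpha$. By Poisson summation, $0<\vartheta(\alpha)\le Ce^{-1/\alpha}$ for $\alpha\le1$. Define
$$J(k)=\sum_{x\ne y}k(x-y)-N\sum_{\lambda\ne0}k(\lambda),$$
$$U_\alpha=\iint G_\alpha(x-y)\,d\nu\,d\nu-N\vartheta(\alpha)=J(G_\alpha)+\frac N\alpha e^{-\alpha N},\qquad W_s(X)=\int_0^\infty U_\alpha\,\alpha^{s/2-1}d\alpha .$$
Since $\nu$ has mass zero, $U_\alpha=O(\alpha)$ at $0$ for fixed $X$. So $W_s$ is holomorphic for $\operatorname{Re}s>-2$. Termwise integration for $s>2$, analytic continuation, and differentiation at $0$ give
$$E_s(X/R)-A_s(N)=\frac{(N/4)^{s/2}}{\Gamma(s/2)}W_s(X)\quad(s\ne0),\qquad E_0(X/R)-A_0(N)=\tfrac12W_0(X).\tag{3}$$
Theorem 1 thus says that $\inf_XW_s(X)\asymp R$.

**The defect.** A *frame* at $x\in S$ is an orientation-preserving linear isometry $O:\mathbb C\to T_xS$. Suppose that $X\cap B(x,3a/2)$ consists of $x$ and six other points. Minimize
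$$\max_{\lambda\in\Lambda,\ |\lambda|=a}|x_\lambda-x-O\lambda|$$
over frames $O$ and labellings $x_\lambda$ of these six points. Let $\epsilon_x$ be the result, truncated to $[1/R,1]$. For all other $x\in X$ put $\epsilon_x=1$. With $V_x$ the Voronoi cell of $x$, define
$$D=D(X)=\sum_{x\in X}\epsilon_x^2\,(1+|V_x|).$$

Fix a small $\epsilon_0>0$. If $\epsilon_x\le\epsilon_0$, choose an optimal frame, and call its six rotations by multiples of $\pi/3$ the *frames of $x$*. In this case $V_x$ is a nearly regular hexagon and $x$ has Delaunay degree six.

For such $x$, write the squared distances to the six neighbours as $a^2(1+u_i)$. Write the angles between consecutive neighbours as $\pi/3+\theta_i$. Then $\epsilon_x\asymp|u|+|\theta|+1/R$, and
$$c|\theta|^2-C|u|^2-CR^{-2}\le|V_x|-1-\tfrac16\sum u_i\le C\epsilon_x^2.\tag{4}$$
Indeed, central projection to the tangent plane gives $|V_x|=F(u,\theta)+O(R^{-2})$, where $F$ is the smooth planar area function. Homogeneity and symmetry give $\partial_{u_i}F(0,0)=1/6$. Also $F(0,\theta)=\frac{a^2}4\sum\tan(\frac\pi6+\frac{\theta_i}2)$ and $\sum\theta_i=0$, so $F(0,\theta)-1\asymp|\theta|^2$. Taylor's formula gives (4).

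## 3. Short-range sums

For $r\ge1$ let $\epsilon(x,r)=\max\{\epsilon_y:y\in X\cap B(x,100r)\}$. Call $x\in X$ *$r$-good* if $\epsilon(x,r)\le c_0r^{-2}$, where $c_0$ is a sufficiently small constant.

**Lemma 1.** Let $x$ be $r$-good and let $O$ be a frame of $x$. For $\lambda\in\Lambda$ with $|\lambda|\le20r$, there are a point $x_\lambda\in X$ and a frame $O_\lambda$ of $x_\lambda$ such that
$$|x_\lambda-x-O\lambda|+r|O_\lambda-O|\le Cr^2\epsilon(x,r)\le10^{-3}.$$
No other point of $X$ is within $a/2$ of $x+O\lambda$. Every point of $X\cap B(x,10r)$ is some $x_\lambda$.

*Proof.* If $y,y'$ are neighbours with small defects, each frame of $y$ is within $C(\epsilon_y+\epsilon_{y'})$ of a frame of $y'$. Follow a shortest lattice path from $0$ to $\lambda$. The error in the frame grows linearly and the error in the position grows quadratically, which gives the estimate.

Each $x_\lambda$ is at distance at least $0.9a$ from the rest of $X$. Since $r^2/R\le c_0$, each point of $S\cap B(x,10r)$ is within $0.7a$ of some $x_\lambda$. The other assertions follow. ∎

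Points with $\epsilon_x\le\epsilon_0$ are uniformly separated and have $|V_x|\le2$. At most $Cr^4D$ points have $\epsilon_y>c_0r^{-2}$. Hence
$$\sum_{x\text{ not }r\text{-good}}(1+|V_x|)\le Cr^6D,\qquad\sum_{x\ r\text{-good}}\epsilon(x,r)^2\le Cr^2D.\tag{5}$$

The next lemma says that the terms linear in the strain cancel. It is in the spirit of Theil's resummation of long bonds [25].

**Lemma 2.** There is an absolute constant $m$ with the following property. Let $k$ be a radial Schwartz function, and put $\|k\|=\sup_{z,\,j\le2}(1+|z|)^m|\nabla^jk(z)|$.

- If $k\ge0$, then $J(k)\ge-C\|k\|D$.
- If every unit ball contains at most $K$ points of $X$, then $|J(k)|\le C_K\|k\|D$.

*Proof.* By a dyadic partition of unity, it suffices to treat $k$ supported in $B(0,r)$ with $\|k\|_{C^2}\le1$, and to obtain errors $O(r^CD)$. Call such errors negligible. By (5), the terms of $J(k)$ belonging to points $x$ that are not $r$-good are negligible in the second case. In the first case they have a negligible lower bound.

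Let $\mathcal X$ be the set of pairs $(x,O)$ with $x$ an $r$-good point and $O$ a frame of $x$. Put
$$q(\lambda)=\sum_{(x,O)\in\mathcal X}\bigl(|x_\lambda-x|^2-|\lambda|^2\bigr).$$
Expand $k(x_\lambda-x)$ in the squared distance. The quadratic terms have negligible sum, by Lemma 1 and (5). It remains to show that $q(\lambda)$ is negligible for $|\lambda|\le2r$.

For $|\mu|=a$, (4) gives $q(\mu)=6a^2\sum_{x\ r\text{-good}}(|V_x|-1)+O(D)$. This is negligible by (5), because $\sum_{x\in X}(|V_x|-1)=0$.

Now let $|\lambda|\le5r$ and $|\mu|=a$. In the quadrilateral $x,x_\lambda,x_{\lambda+\mu},x_\mu$, the sum of the squared sides exceeds the sum of the squared diagonals by
$$|x-x_\lambda+x_{\lambda+\mu}-x_\mu|^2\le Cr^4\epsilon(x,r)^2 .$$
By Lemma 1, each shift $(x,O)\mapsto(x_\lambda,O_\lambda)$ is injective on $\mathcal X$, and shifts compose additively where they are defined. By (5), the image of a shift differs from $\mathcal X$ by a negligible number of elements. Summing over $\mathcal X$, we find that
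$$q(\lambda+\mu)+q(\lambda-\mu)-2q(\lambda)-2q(\mu)$$
is negligible.

Choose minimal vectors $e_1,e_2$ whose sum is also minimal. The second differences of $q$ in the directions $e_1,e_2$ are negligible, and so are its values at $0,e_1,e_2,e_1+e_2$. Summing first along $e_1$ and then along $e_2$ finishes the proof. ∎

## 4. The energy controls the defect

**Proposition A.** For $s>-2$ and every $X$, we have $W_s(X)\ge cD(X)-CR^{4/5}$.

Narrow Gaussians supply the term $cD$.

**Lemma 3.** There is $\alpha_0$ such that $U_\alpha\ge e^{-t}(cD-Ct)$ for all $\alpha\ge\alpha_0$, where $t=\pi a^2\alpha$.

*Proof.* Put
$$H_x=\sum_{y:\ 0<|x-y|\le1.2a}e^{-t(|x-y|^2/a^2-1)}-6+6t(|V_x|-1).$$
We first show that, for large $t$,
$$\sum_xH_x\ge cD-Ct.\tag{6}$$

Use (4) and the inequality $e^{-v}-1+v\ge\frac13\min(v^2,|v|)$. They give a constant $\epsilon_*\le\epsilon_0$ such that, for large $t$ and $\epsilon_x\le\epsilon_*$,
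$$H_x\ge\sum_i(e^{-tu_i}-1+tu_i)+6t\bigl(c|\theta|^2-C|u|^2-CR^{-2}\bigr)\ge c\epsilon_x^2-CtR^{-2}.\tag{7}$$

In an $a$-separated planar set, every Voronoi cell has area at least $1$, with equality only for the regular hexagon of inradius $a/2$ [9]. In the equality case there is no seventh neighbour at distance less than $\sqrt3a$. Also, a convex cell of area near $1$ that contains a disc of radius near $a/2$ about $x$ lies in $B(x,3)$.

By compactness there is therefore $\eta\in(0,1)$ with the following property for large $R$. If $X\cap B(x,10)$ is $(1-\eta)a$-separated and $\epsilon_x>\epsilon_*$, then $|V_x|\ge1+\eta$. For such $x$ and large $t$ we have $H_x\ge1+|V_x|$.

Call $x$ *crowded* if another point is within $(1-\eta)a$ of it. Every point satisfies $H_x\ge6t|V_x|-6-6t$, and a crowded point gains a further $e^{\eta t}$. Only boundedly many uncrowded points lie within distance $10$ of a given crowded point. So for large $t$, the sum of $H_x$ over all points within distance $10$ of the crowded set is at least the corresponding sum of $1+|V_x|$. Together with (7), this proves (6).

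Now take a smooth radial cutoff $0\le\chi\le1$ that vanishes for $|z|\le1.2a$ and equals $1$ for $|z|\ge1.4a$. Since $\sum|V_x|=N$, we have $J((1-\chi)G_\alpha)\ge e^{-t}\sum H_x$. Lemma 2 gives $J(\chi G_\alpha)\ge-Ct^Ce^{-1.44t}D$, which is absorbed for large $t$. ∎

For the other Gaussians we transfer the planar linear programming bound to $S$. Let $P\ge N$ be the number of pairs $(x,y)\in X^2$ with $|x-y|\le1$.

**Lemma 4.** For $(\log R)^{-2}\le\alpha\le\alpha_0$, we have $U_\alpha\ge-CR^{-4/3}(\log R)^CP$.

*Proof.* Let $\ell=R^{2/3}$, and let $\pi_p$ be the Lambert equal-area projection centred at $p\in S$. Take a smooth radial $\chi\ge0$ supported in the unit ball with $\int_{\mathbb R^2}\chi^2=1$, and put $\chi_p(x)=\ell^{-1}\chi((x-p)/\ell)$. For radial $k$ on $\mathbb R^2$, define the rotation-invariant kernel
$$\mathcal Tk(x,y)=\int_Sk(\pi_px-\pi_py)\,\chi_p(x)\chi_p(y)\,dp .$$
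The map $\mathcal T$ preserves nonnegativity and positive definiteness, and $\mathcal Tk(x,x)=k(0)$.

Take $f$ from the planar theorem and put $h=G_\alpha-f\ge0$, so that $h(0)-\hat h(0)=\vartheta(\alpha)$. Since $\pi_p$ preserves area, Young's inequality gives $\iint\mathcal Th\,d\sigma\,d\sigma\le N\hat h(0)$. Hence
$$\iint\mathcal TG_\alpha\,d\nu\,d\nu\ge\iint\mathcal Th\,d\nu\,d\nu=\sum_{x,y}\mathcal Th(x,y)-\iint\mathcal Th\,d\sigma\,d\sigma\ge N\vartheta(\alpha).\tag{8}$$

We compare $\mathcal TG_\alpha$ with $G_\alpha$. The principal stretches of $\pi_p$ at angular distance $\tau$ from $p$ are $\cos(\tau/2)^{\pm1}$. On $B(p,\ell)$ its Hessian is $O(\ell/R^2)$. So for $x,y\in B(p,\ell)$ and $r=|x-y|$,
$$|\pi_px-\pi_py|^2=r^2\bigl(1+b\cos2\varphi+O((1+r)R^{-4/3})\bigr).$$
Here $b=O(R^{-2/3})$ depends only on $|x-p|$, and $\varphi$ is the angle at $x$ between the directions of $y$ and $p$. Moreover,
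$$\int\chi_p(x)^2\,b\cos2\varphi\,dp=0,\qquad 2-2\int\chi_p(x)\chi_p(y)\,dp=\int(\chi_p(x)-\chi_p(y))^2dp\le\frac{Cr^2}{\ell^2}.$$
By Cauchy–Schwarz, $\int\chi_p(x)\chi_p(y)\,b\cos2\varphi\,dp=O(rR^{-4/3})$. Expanding the exponential now gives
$$|\mathcal TG_\alpha(x,y)-G_\alpha(x-y)|\le CR^{-4/3}(1+r)^Ce^{-\alpha r^2}.\tag{9}$$

At most $C(1+r)^2P$ pairs of points are within distance $r$, as one sees by partitioning $S$ into cells of diameter at most one and using Cauchy–Schwarz. So (8) and (9) prove the lemma. ∎

*Proof of Proposition A.* For $\alpha\le(\log R)^{-2}$, positive definiteness gives $U_\alpha\ge-N\vartheta(\alpha)$. This range contributes at least $-C$ to $W_s$.

On $[\alpha_0,2\alpha_0]$ we have the trivial bound $U_\alpha\ge cP-CN$. Average it with Lemma 3, giving it weight $R^{-6/5}$. Use Lemmas 3 and 4 on the remaining ranges. The result is
$$W_s\ge cD-C+R^{-6/5}(cP-CN)-CR^{-4/3}(\log R)^CP\ge cD-CR^{4/5}.\qquad∎$$

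## 5. Curvature forces defects

If $X$ lies in a closed hemisphere, then $D\ge cN$. Otherwise fix a Delaunay triangulation of $X$. Given $M\ge10$, let $\Sigma$ consist of:

- the points of $S$ at distance more than $M$ from $X$;
- the points of $X$ within $1/M$ of another point of $X$;
- the vertices of degree other than six.

**Proposition B.** Suppose that $R$ is large in terms of $M$, and that $\Sigma$ is covered by $n$ unit balls. Then for $1\le L\le\sqrt R$,
$$R\le C_M\,(Ln+D/L+L).\tag{10}$$
In particular, $D(X)\ge cR$ for every $X$.

*Proof.* Constants may depend on $M$, but not on $L$.

*Step 1: an elliptic estimate.* Let $K$ be the canonical bundle of $S$. Suppose that sections $q$ of $K^6$ and $p$ of $K^5\otimes\bar K$ satisfy $\nabla^{0,1}q=\nabla^{1,0}p+g$. We claim that
$$\|q\|_{L^1}\le CR\,(\|p\|_{L^2}+\|g\|_{L^1}).\tag{11}$$
By scaling, take $R=1$. Since $K^6$ has degree $-12$, the elliptic operator $\nabla^{0,1}$ has no kernel on it. Its adjoint therefore maps $W^{1,4}$ onto $L^4$.

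So each section $\phi$ with $|\phi|\le1$ can be written as $(\nabla^{0,1})^*\psi$, with $\|\psi\|_\infty+\|\nabla\psi\|_2\le C\|\psi\|_{W^{1,4}}\le C$. Then $\langle q,\phi\rangle=\langle\nabla^{1,0}p+g,\psi\rangle$, and integration by parts gives (11).

*Step 2: crystal coordinates.* Let $\Omega=\{z\in S:\operatorname{dist}(z,\Sigma)>10LM\}$, and let $z\in\Omega$. The triangles meeting $B(z,2L)$ have circumradius at most $M$, sides at least $1/M$, and vertices of degree six.

Map each of them to an equilateral triangle of side $a$, by central projection followed by an orientation-preserving affine map. The degrees are six and the cap is simply connected, so these maps fit together into a Lipschitz map $\Phi:S\cap B(z,2L)\to\mathbb C$ taking triangles into triangles of $\Lambda$. It is unique up to
$$\Phi\mapsto\xi\Phi+\lambda,\qquad\xi^6=1,\quad\lambda\in\Lambda.\tag{12}$$
On a triangle with vertex $x$, the differential $d\Phi$ is within $C\epsilon_x$ of an orientation-preserving isometry. Put
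$$e(z)^2=L^{-2}\sum_{x\in X\cap B(z,5LM)}\epsilon_x^2 .$$
Then $c/R\le e\le C$ on $\Omega$, and $\int_\Omega e^2\le CD$.

The rigidity theorem of Friesecke, James and Müller [10] says that, on a planar disc,
$$\min_{O\in SO(2)}\|\nabla v-O\|_{L^2}\le C\|\operatorname{dist}(\nabla v,SO(2))\|_{L^2},$$
with $C$ independent of the radius. Apply it after projecting the cap orthogonally to the tangent plane at $z$. The metric error is $O(L^2/R^2)=O(e(z))$. With Poincaré's inequality, we find that $\Phi$ differs from a rigid motion by at most $CLe(z)$ in root mean square on the cap.

Let $\Psi(z')=\int_SL^{-2}\phi((z'-w)/L)\,\Phi(w)\,dw$ for $z'$ near $z$. Here $\phi\ge0$ is smooth, radial, supported in the unit ball, and has planar integral one. By (2), the kernel has integral one on $S$, so $\Psi$ also transforms by (12). Differentiating the kernel gives, at $z$,
$$|\bar\partial\Psi|+\bigl||\partial\Psi|-1\bigr|+L|\nabla^2\Psi|\le Ce.\tag{13}$$
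Norms are normalized so that $|\partial\Psi|=1$ for an orientation-preserving isometry.

*Step 3: the sextic differential.* Choose a smooth cutoff $0\le\chi\le1$ supported in $\Omega$, with $|\nabla\chi|\le C/L$ and $|\{\chi\ne1\}|\le CL^2n$. The sections
$$q=\chi\,(\partial\Psi)^6,\qquad p=6\chi\,(\partial\Psi)^5\otimes\bar\partial\Psi$$
are invariant under (12), so they are globally defined.

Since $\nabla^{0,1}\partial\Psi=\nabla^{1,0}\bar\partial\Psi$, the terms $6\chi(\partial\Psi)^5\nabla^{0,1}\partial\Psi$ cancel in $g=\nabla^{0,1}q-\nabla^{1,0}p$. By (13),
$$|g|\le C|\nabla\chi|+C\chi|\bar\partial\Psi||\nabla^2\Psi|\le C|\nabla\chi|+C\chi e^2/L .$$
Thus
$$\|g\|_1\le C(Ln+D/L),\qquad\|p\|_2\le C\sqrt D,\qquad\|q\|_1\ge N-CL^2n-CR\sqrt D .$$
Insert these in (11) and use $\sqrt D\le D/L+L$. This gives (10).

Finally take $M=10$ and $L=1$. Points of $\Sigma\cap X$ have $\epsilon_x>\epsilon_0$. Take a maximal $1$-separated subset of $\Sigma\setminus X$. The caps of radius $1/2$ about its points are disjoint, and they are covered by cells $V_x$ with $\epsilon_x>\epsilon_0$. So we may take $n\le CD$, and (10) gives $D\ge cR$. ∎

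## 6. The construction

A grain boundary of small angle $\theta$ costs about $\theta\log(1/\theta)$ per unit length, as found by Read and Shockley [22]. We use boundaries of total length $2^kR$ and angle $4^{-k}$, for $k=0,1,2,\dots$, so that the costs sum to $O(R)$. The same summability underlies branched transport [27]. This is only motivation, and everything needed is proved below.

### 6.1. A graded mesh

Divide $S$ into six faces by projecting a cube. Parametrize each face by a square whose side is a power of two in $[R,2R)$. These parametrizations are uniformly bi-Lipschitz. We identify closed dyadic squares $Q$, of side $\ell(Q)$ and centre $c_Q$, with their images.

Choose any frame at the centre of each face. Given the frame $O_Q$ at $c_Q$, parallel transport it along geodesics to the centres of the four children of $Q$. Put $\Phi_Q=O_Q^{-1}\exp_{c_Q}^{-1}$.

On $Q$, the differential $d\Phi_Q$ is within $C\ell(Q)^2/R^2$ of parallel transport to $c_Q$ followed by $O_Q^{-1}$. The holonomy of a triangle is its area divided by $R^2$. Summing a geometric series, we get
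$$|d\Phi_{Q'}-d\Phi_Q|\le C\ell(Q)^2/R^2\quad\text{on }Q',\text{ whenever }Q'\subset Q.\tag{14}$$

Let $\hat Q$ be the smallest dyadic square containing $Q$ in its interior, and put $b(Q)=\ell(\hat Q)$. Put $b(Q)=\infty$ if $Q$ meets the boundary of its face. Starting from the faces, subdivide $Q$ whenever
$$\ell(Q)>1\quad\text{and}\quad\ell(Q)\,b(Q)^2>R^2 .$$
Call the final squares *tiles*.

**Lemma 5.**

(a) Tiles have side at most $R^{2/3}$. Those meeting the boundary of a face have side $1$. The sides of touching tiles differ by a factor of at most $2$.

(b) For touching tiles, $|d\Phi_Q-d\Phi_{Q'}|\le C/\ell(Q)$ on $Q\cap Q'$.

(c) There are at most $CR\ell^{-1/2}$ tiles of side $\ell$.

(d) Each tile $Q$ lies within $C\ell(Q)$ of the lines of a fixed grid of spacing comparable to $R^{2/3}$.

*Proof.* (a) The first two claims follow from the stopping rule. Suppose that $Q'$ touches $Q$ and $\ell(Q')\le\ell(Q)/4$. Then the parent of $Q'$ lies in the interior of $\hat Q$ and is smaller than $Q$. It would not have been subdivided, a contradiction.

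(b) This is trivial if $\ell(Q)=1$. Otherwise both tiles lie in $\hat Q$, and (14) gives the bound $Cb(Q)^2/R^2\le C/\ell(Q)$.

(c), (d) The parent of a tile of side $\ell$ has $b>B:=R/\sqrt{2\ell}$. It therefore meets every dyadic grid of spacing at most $B$. There are at most $CR^2/(B\ell)$ such parents, and $B\ge R^{2/3}/\sqrt2$. ∎

Let $Z$ be the set of tile centres, and put $\beta(z)=(1+\operatorname{dist}(z,Z))^{-1}$. By (a), $\beta(z)\asymp(1+|z-c_Q|)^{-1}$ on $Q$, and $\beta\ge cR^{-2/3}$. By (c),
$$\#Z\le CR,\qquad\int\beta\le C\sum_Q\ell(Q)\le CR^{4/3},\qquad\int\beta^{7/4}\le C\sum_Q\ell(Q)^{1/4}\le CR.\tag{15}$$
We also have
$$r^{-2}\int_{S\cap B(z,r)}\beta\le Cr^{-1/3}\qquad(z\in S,\ 1\le r\le2R).\tag{16}$$
To see this, put $H=r^{1/3}$. By (d), tiles of side at most $H$ fill a fraction $O(H/r+H/R^{2/3})=O(r^{-1/3})$ of the cap. Every other tile meeting the cap contributes at most $C\min(\ell(Q),r)$ to the integral, and these contributions sum to $O(r^2/H)$.

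### 6.2. A crystal with exactly $N$ points

Call a set *quasi-uniform* if it is $c$-separated and every point of $S$ is within $C$ of it.

**Lemma 6.** There is a quasi-uniform $N$-point set $Y\subset S$ whose defects satisfy $\epsilon_y\le C\beta(y)$.

*Proof.* Give each tile a factor $t_Q\in\{1\pm K_1R^{-2/3}\}$, where $K_1$ is a constant fixed below. We glue the maps $t_Q\Phi_Q$ into one map $\Phi:S\setminus Z\to\mathbb C/\Lambda$.

Cut the tile boundaries into edges at all tile corners. For each edge fix an adjacent tile $Q$. On that edge let $\Phi$ be $t_Q\Phi_Q$ plus an affine function bounded by $a$, chosen so that the sum lies in $\Lambda$ at both ends. Modulo $\Lambda$, this is continuous on the union of the edges.

By Lemma 5(a),(b), for every tile $Q$ the difference $\Phi-t_Q\Phi_Q$ has derivative $O(1/\ell(Q))$ along $\partial Q$. Extend this difference to $Q\setminus\{c_Q\}$ so that it is constant on rays from $c_Q$. Then
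$$|d\Phi-t_Q\,d\Phi_Q|\le C/|z-c_Q|\quad\text{on }Q.\tag{17}$$

So if $\beta(z)$ is small, then in normal coordinates on $B(z,10)$, the differential $d\Phi$ is within $C\beta(z)$ of a constant rotation. For a large constant $K_2$, put
$$Y^0=\{z:\Phi(z)=0,\ \operatorname{dist}(z,Z)\ge K_2\}.$$
This set is $a/2$-separated. Near each $z$ with $\operatorname{dist}(z,Z)\ge K_2+10$, it is within $C\beta(z)$ of a copy of $\Lambda$. By (16), every cap of a sufficiently large fixed radius contains such a $z$. So $Y^0$ is quasi-uniform, with defects at most $C\beta$.

It remains to adjust the cardinality. The density $\rho=\sum_{y\in Y^0}1_{V_y}/|V_y|$ satisfies $|\rho-1|\le C\beta$. Hence
$$\#(Y^0\cap Q)=|Q|+O(\ell(Q)).\tag{18}$$

Suppose that all $t_Q$ have the same value $t$. Then the constant in (17) does not depend on $K_1$. So $|\rho-t^2|\le C'\beta$ at distance at least $K_2+20$ from $Z$, with $C'$ independent of $K_1$. By (15),
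$$|\#Y^0-t^2N|\le C''R^{4/3}+O_{K_1}(R),$$
with $C''$ independent of $K_1$. Fix $K_1$ so large that $\#Y^0<N$ for the smaller value of $t$, and $\#Y^0>N$ for the larger.

Now switch the factors from the smaller value to the larger, one tile at a time. Each switch changes $\Phi$ on boundedly many tiles. By (18), it changes $\#Y^0$ by $O(R^{2/3})$. So at some stage $0\le N-\#Y^0\le CR^{2/3}$.

Add the missing points at unit spacing along one edge of a face. That edge has length comparable to $R$ and lies within an absolute distance of $Z$. For large $K_2$ it is therefore at distance at least $1$ from $Y^0$, and the enlarged set has all the required properties. ∎

### 6.3. Removing charges and dipoles

Long-range energies are sensitive to small fluctuations of density. We remove these by transport along the heat flow, a device of Moser type used by Kim and Milman [15].

Fix $\phi$ as in §5. Let $V^0$ be the Voronoi hexagon of $\Lambda$, and let $m^0=\phi*1_{V^0}$, viewed as a probability measure on $\mathbb C$. By symmetry it has mean zero and covariance $\kappa I$ for some $\kappa>0$. Put $\nu^0=m^0-\delta_0$.

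**Lemma 7.** There are a quasi-uniform $N$-point set $X$, numbers $\gamma_x\ge\epsilon_x$ with $\sum\gamma_x^2\le CR$, and a decomposition $-\nu=\sum_{x\in X}\nu_x$ with the following properties.

(i) The signed measure $\nu_x$ has mass zero, total variation at most $C$, and support in $B(x,C)$.

(ii) Its first moment is $\int w\,d\nu_x(w)=-\kappa x/R^2+O(\gamma_x/R)$.

(iii) If $\epsilon_x\le\epsilon_0$, $O$ is a frame of $x$, and $F$ is Lipschitz on $B(x,C)$, then
$$\Bigl|\int F\,d\nu_x-\int F(x+Ou)\,d\nu^0(u)\Bigr|\le C\gamma_x\operatorname{Lip}F .$$

*Proof. Step 1: transport.* Take $Y$ from Lemma 6 and put $\rho=\sum_{y\in Y}1_{V_y}/|V_y|$. Then $c\le\rho\le C$, $\int\rho=N$ and $|\rho-1|\le C\beta$. Put
$$\rho_t=e^{t\Delta}(\phi*\rho),\qquad v_t=-\nabla\log\rho_t .$$
Since $\partial_t\rho_t+\operatorname{div}(\rho_tv_t)=0$, the flow $T_t$ of $v_t$ carries $\rho_0\sigma$ to $\rho_t\sigma$.

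Write $r=\min(\sqrt{1+t},R)$ and
$$\beta_r(z)=r^{-2}\int_S(1+|z-w|/r)^{-3}\beta(w)\,dw .$$
For $j=1,2$ we have $|\nabla^j\rho_t|\le Cr^{-j}e^{-t/R^2}\beta_r$. For $t\le1$, put the derivatives on $\phi$. For $1\le t\le R^2$, use the Gaussian bounds for derivatives of the heat kernel. For $t\ge R^2$, use the spectral gap $2/R^2$.

By (16), $\|\beta_r\|_\infty\le Cr^{-1/3}$. By (15) and Young's inequality, $\int\beta_r^{7/4}\le CR$. Hence $\|\beta_r\|_2^2\le CRr^{-1/12}$. With $g_t=r^{-2}e^{-t/R^2}\beta_r$, it follows that
$$|\nabla v_t|\le Cg_t,\qquad\int_0^\infty\|g_t\|_\infty\,dt\le C,\qquad\int_0^\infty\|g_t\|_2\,dt\le C\sqrt R.\tag{19}$$
So the maps $T_t$ are uniformly bi-Lipschitz. They converge to a map $T$ carrying $\rho_0\sigma$ to $\sigma$.

Put $\gamma(z)=\beta(z)+\int_0^\infty g_t(T_tz)\,dt$. Then $1/R\le\gamma\le C$, and the values of $\gamma$ at points a bounded distance apart are comparable. By (15), (19) and Minkowski's inequality,
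$$\sum_{y\in Y}\gamma(y)^2\le C\int\gamma^2\le CR .$$
On any cap of fixed radius about $y$, Gronwall's inequality shows that $T$ changes distances by $O(\gamma(y))$. Comparing distances to the vertices of a unit triangle, we see that $T$ is within $O(\gamma(y))$ of an isometry on that cap.

*Step 2: barycentres.* Let $m_y$ be the image under $T$ of the probability measure $(\phi*1_{V_y})\,\sigma/|V_y|$. Then $\sum_ym_y=\sigma$. Tested against Lipschitz functions, $m_y$ is within $O(\gamma(y))$ of a tangent copy of $m^0$ centred at $Ty$. When $\gamma(y)$ is small, this copy is aligned with the six neighbours of $Ty$ in $T(Y)$, up to $O(\gamma(y))$.

Let $\bar y$ be the radial projection to $S$ of the barycentre of $m_y$. Then $|\bar y-Ty|\le C\gamma(y)$. Since $\bar y\cdot(w-\bar y)=-|w-\bar y|^2/2$ for $w\in S$,
$$\int(w-\bar y)\,dm_y=-\frac{\bar y}{2R^2}\int|w-\bar y|^2dm_y=-\frac{\kappa\bar y}{R^2}+O(\gamma(y)/R).\tag{20}$$

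*Step 3: separation.* For a small constant $\gamma_0$, each $\bar y$ with $\gamma(y)\le\gamma_0$ is at distance at least $a/2$ from the others. Treat the remaining labels $y$ in turn. Let $y'$ be a nearest neighbour of $y$ in $Y$. Move the current points labelled $y$ and $y'$ on $S$ by $v+O(1/R)$ and $-v+O(1/R)$, where $v$ is a tangent vector with $|v|\le1$.

Each label is moved boundedly many times, so unit balls always contain boundedly many points. By an area count, we can choose $v$ so that both moved points end at distance at least $c$ from each other and from all other points.

Let $X$ be the final set, with $x\in X$ corresponding to $y\in Y$. It is quasi-uniform. Every moved label has $\gamma\ge c$, so $|x-Ty|\le C\gamma(y)$ for all $y$. Hence $\epsilon_x\le\gamma_x:=C\gamma(y)$.

Let $\nu_x$ be $m_y-\delta_{\bar y}$, plus the old Dirac masses minus the new ones from step $y$, if that step occurred. The added part has mass zero and first moment $O(1/R)$, and it occurs only when $\gamma(y)>\gamma_0$. So (i)–(iii) follow from Step 2 and (20). ∎

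## 7. The energy of the construction

**Proposition C.** The set $X$ of Lemma 7 satisfies $W_s(X)\le C_sR$ for every $s>-2$.

*Proof.* Note that $D(X)\le CR$. Fix a real radial Schwartz function $\psi$ on $\mathbb R^3$ whose Fourier transform equals $1$ near $0$ and is supported in the unit ball. The dual lattice of $\Lambda$ has minimal distance $a>1$. So Poisson summation gives, for every frame $O$ and every $z\in\mathbb R^3$,
$$\sum_{\lambda\in\Lambda}\psi(z-O\lambda)=\int_{\mathbb C}\psi(z-Ou)\,du.\tag{21}$$
The same holds for $G_\alpha*\psi*\psi$. Convolutions in this section are in $\mathbb R^3$.

*Step 1: the short-range part.* Put
$$k_1=\int_0^1(G_\alpha-G_\alpha*\psi*\psi)\,\alpha^{s/2-1}d\alpha,\qquad k_2=\int_1^\infty G_\alpha\,\alpha^{s/2-1}d\alpha .$$
The Fourier transform shows that $k_1$ is a Schwartz function. The function $k_2$ agrees with a Schwartz function at all distances at least the separation constant of $X$. By (2), (21) and Lemma 2,
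$$W_s=I+J(k_1)+J(k_2)+O(1)=I+O(R),$$
where, with $\varrho=\psi*\nu$,
$$I=\int_0^1\alpha^{s/2-1}\iint G_\alpha(z-z')\varrho(z)\varrho(z')\,dz\,dz'\,d\alpha .$$

*Step 2: writing $\varrho$ as a double divergence.* Let $\Pi_w$ be the orthogonal projection onto $T_wS$. Define
$$F_1(z)=\sum_x\psi(z-x)\int w\,d\nu_x(w)+\frac\kappa{R^2}\int_Sw\,\psi(z-w)\,dw,$$
$$F_2(z)=\sum_x\int\!\!\int_0^1(1-t)(w-x)^{\otimes2}\psi\bigl(z-x-t(w-x)\bigr)\,dt\,d\nu_x(w)-\frac\kappa2\int_S\Pi_w\,\psi(z-w)\,dw .$$
Then
$$\varrho=\operatorname{div}F_1-\operatorname{div}\operatorname{div}F_2.\tag{22}$$
Indeed, the sums over $x$ give $\varrho$ by Taylor's formula and Lemma 7(i). The integrals over $S$ cancel, because $\int_S\Delta_Sh=0$ and $\Delta_Sh=\Pi_w:\nabla^2h-2R^{-2}w\cdot\nabla h$.

We claim that for every $m$,
$$R|F_1(z)|+|F_2(z)|\le C_m\sum_x\gamma_x(1+|z-x|)^{-m}.\tag{23}$$

Let $x_0\in X$ be nearest to $z$, and take a frame $O$ of $x_0$ (any frame if $\epsilon_{x_0}>\epsilon_0$). Form flat versions of $F_1,F_2$ by the following replacements:

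- replace $X$ by $x_0+O\Lambda$, and $S$ by its tangent plane at $x_0$;
- in $F_2$, replace each $\nu_x$ by the corresponding copy of $\nu^0$, and $\Pi_w$ by $\Pi_{x_0}$;
- in $F_1$, replace each first moment by $-\kappa x_0/R^2$, and the factor $w$ in the last integral by $x_0$.

Both flat versions vanish, by (21) and the definition of $\kappa$.

Write $\psi=\sum_r\psi_r$ over $r=1,2,4,\dots$, with $\psi_r$ supported in $B(0,r)$ and $\|\psi_r\|_{C^1}$ decreasing faster than any power of $r$. If $\operatorname{dist}(z,S)>Cr$, then $\psi_r$ contributes nothing to either version.

Otherwise let $\gamma^*$ be the maximum of $\gamma_x$ over $B(z,C'r)$, with $C'$ large. The contributions of $\psi_r$ to the true and flat versions of $RF_1$ and $F_2$ differ by at most
$$Cr^C\|\psi_r\|_{C^1}\,\gamma^*.$$
If $\gamma^*\le cr^{-2}$, this follows from Lemma 1, Lemma 7(ii),(iii) and $\gamma^*\ge1/R$. If $\gamma^*>cr^{-2}$, it follows by bounding the two versions separately. Summing over $r$ proves (23).

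*Step 3: the long-range part.* For $j=2,3,4$ we have $s+j>0$, and so
$$\int_0^1|\nabla^jG_\alpha(z)|\,\alpha^{s/2-1}d\alpha\le C(1+|z|)^{-s-j}.$$
Insert (22) in $I$, integrate by parts, and apply (23) with $m$ large. Since $|x-y|\le2R$,
$$|I|\le C\sum_{x,y}\gamma_x\gamma_y\sum_{j=2}^4R^{j-4}(1+|x-y|)^{-s-j}\le C\sum_{x,y}\frac{\gamma_x\gamma_y}{(1+|x-y|)^{s+4}} .$$
As $s+4>2$ and $X$ is separated, the last kernel has bounded row sums. Hence $|I|\le C\sum\gamma_x^2\le CR$. ∎

## 8. Proofs of the theorems

**Theorem 1.** Propositions A and B give, for every $X$ and large $N$,
$$W_s(X)\ge cD(X)\ge c'R.\tag{24}$$
Proposition C gives the matching upper bound. Now apply (3), noting that $\Gamma(s/2)<0$ for $-2<s<0$. ∎

**Theorem 2.** The set $X$ of Lemma 7 does not depend on $s$. By (3), (24) and Proposition C, the set $X/R$ has the required energy. Since $X$ is separated, it suffices to compute it to accuracy $N^{-3}$. Every threshold in the construction has slack, so all comparisons may be made approximately.

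The mesh has $O(R)$ tiles, so Lemma 6 requires trying $O(R)$ choices of the factors $t_Q$. For each choice, $\Phi$ is explicit and is uniformly locally bi-Lipschitz away from $Z$. Its zeros are found to accuracy $1/N$ by a search on a grid of polynomial size. Errors of this size preserve the conclusion of Lemma 6, so we take the computed set as $Y$.

The Voronoi cells of $Y$ are computable in polynomial time. The derivatives of $\rho_t$ of each fixed order are uniformly bounded. Quadrature and a spherical harmonic expansion of polynomial degree therefore give $v_t$ to any inverse-polynomial accuracy.

Since $|v_t|\le Ce^{-t/R^2}$, the flow may be stopped at time $O(N\log N)$. Euler's method with inverse-polynomial step size computes it, because by (19) errors are amplified only by a bounded factor. The barycentres are then computed by quadrature. The separating moves are chosen from a fixed finite grid of vectors. ∎

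**Theorem 3.** For an extremal set, (24) and Proposition C give $D\le CR$. Chebyshev's inequality gives part 1. It also gives the upper bound in part 2, since a vertex of degree other than six has $\epsilon_x>\epsilon_0$.

Rescaled minimizers are known to be quasi-uniform in the three stated cases.

- For $s=1$ this is due to Dahlberg [6]; see also [11].
- For $s>2$ it is proved in [16] and [12].
- For $s=0$, separation is proved in [21]. Logarithmic minimizers are the Fekete points of $\mathcal O(N-1)$ on $\mathbb{CP}^1$. By [17], each cap of radius $r$ in $S$ contains $(1+O(1/r))\pi r^2$ of them, which bounds the covering radius.

So for a suitable fixed $M$, the set $\Sigma$ consists exactly of the $n$ vertices of degree other than six. Proposition B gives $R\le C(Ln+R/L+L)$. Choosing $L$ to be a large constant yields $n\ge cR$. ∎

We do not know whether $(\mathcal E_s(N)-A_s(N))/N^{(1+s)/2}$ converges. For general background on these energies, see [13].

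## References

1. D. Armentano, C. Beltrán, M. Shub, Minimizing the discrete logarithmic energy on the sphere: the role of random polynomials, *Trans. AMS* 363 (2011).
2. A. R. Bausch et al., Grain boundary scars and spherical crystallography, *Science* 299 (2003).
3. L. Bétermin, E. Sandier, Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere, *Constr. Approx.* 47 (2018).
4. J. Brauchart, D. Hardin, E. Saff, The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere, *Contemp. Math.* 578 (2012).
5. H. Cohn, A. Kumar, Universally optimal distribution of points on spheres, *J. AMS* 20 (2007).
6. B. Dahlberg, On the distribution of Fekete points, *Duke Math. J.* 45 (1978).
7. V. de la Torre, J. Marzo, Expected energy of zeros of elliptic polynomials, arXiv:2211.07599.
8. M. Faulhuber, P. Petersen, Uniqueness of the hexagonal lattice's universal optimality, arXiv:2611.06278.
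9. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.
10. G. Friesecke, R. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* 55 (2002).
11. D. Hardin, T. Michaels, E. Saff, A comparison of popular point configurations on $\mathbb S^2$, arXiv:1607.04590.
12. D. Hardin, E. Saff, J. Whitehouse, Quasi-uniformity of minimal weighted energy points on compact metric spaces, *J. Complexity* 28 (2012).
13. S. Borodachov, D. Hardin, E. Saff, *Discrete Energy on Rectifiable Sets*, Springer, 2019.
14. R. Kabra et al., A linear-time construction on $\mathbb S^2$ achieving a sublinear energy gap on Smale's seventh problem, arXiv:2611.15783.
15. Y.-H. Kim, E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, *Math. Ann.* 354 (2012).
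16. A. Kuijlaars, E. Saff, Asymptotics for minimal discrete energy on the sphere, *Trans. AMS* 350 (1998).
17. N. Lev, J. Ortega-Cerdà, Equidistribution estimates for Fekete points on complex manifolds, *J. Eur. Math. Soc.* 18 (2016).
18. OpenAI, preprint on the universal optimality of the triangular lattice, 2026; cited here through [8].
19. M. Petrache, S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn–Kumar conjecture, *Proc. AMS* 148 (2020).
20. E. Rakhmanov, E. Saff, Y. Zhou, Minimal discrete energy on the sphere, *Math. Res. Lett.* 1 (1994).
21. E. Rakhmanov, E. Saff, Y. Zhou, Electrons on the sphere, in *Computational Methods and Function Theory 1994*, World Scientific, 1995.
22. W. Read, W. Shockley, Dislocation models of crystal grain boundaries, *Phys. Rev.* 78 (1950).
23. S. Smale, Mathematical problems for the next century, *Math. Intelligencer* 20 (1998).
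24. S. Steinerberger, A set of points on the sphere with small Riesz energy, arXiv:2607.08049.
25. F. Theil, A proof of crystallization in two dimensions, *Comm. Math. Phys.* 262 (2006).
26. *Rigidity of the Abrikosov lattice*, arXiv:2612.10083.
27. Q. Xia, Optimal paths related to transport problems, *Commun. Contemp. Math.* 5 (2003).
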